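\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theo}[prop]{Theorem}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\newtheorem{say}[prop]{}

\newcommand{\PP}{\mathbb P}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\FF}{\mathbb F}
\newcommand{\kk}{\mathbf k}
\newcommand{\bK}{\mathbf K}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\fM}{\mathfrak M}
\newcommand{\Mbar}{\overline{\mathcal M}}
\newcommand{\Mo}{\mathring M}
\newcommand{\git}{/\!\!/}
\DeclareMathOperator{\Hom}{Hom}
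\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\Sym}{Sym}

\title[Curves of Genus $g\le n$ in $\PP^n$]
{A Normal Crossings Compactification of the Space of Curves of Genus $g\le n$ in $\PP^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For all $n\ge g\ge 2$, we construct a smooth proper modular compactification, with normal crossings boundary, of the space of maps from smooth curves of genus $g$ to $\PP^n$ whose image spans at least a $\PP^g$. It is defined over $\ZZ$, and it differs from Kontsevich's space by a variation of GIT quotient.
\end{abstract}

\maketitle

\section{Introduction}

Let $V$ be a free abelian group of rank $n+1\ge 2$, and let $g\ge 2$ and $d\ge 1$ be integers. Write $\cK(V)$ for Kontsevich's stack of stable maps of genus $g$ and degree $d$ to $\PP^n=\PP(V)$. For $0\le r\le n$, let
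\[
\Mo^r\subset \cK(V)
\]
be the open substack of maps whose source is smooth and whose image spans a linear subspace of dimension at least $r$. Thus $\Mo^n$ is the space of nondegenerate maps. A \emph{normal crossings compactification} of a stack is a smooth proper stack containing it as the complement of a relative normal crossings divisor.

Hu, Lin and Shao \cite{HLS} obtained such a compactification for maps from $\PP^1$ by blowing up the Quot scheme. They left two problems: to pass to higher genus, and to compare with stable maps. In higher genus the spaces $\cK(V)$ have arbitrary singularities \cite{Va}. For this reason Vakil and Zinger, who settled genus one, expected no natural smooth model of the space of maps in arbitrary genus \cite{VZ1}. The purpose of this paper is to construct one for $\Mo^r$ whenever $r\ge g$. In particular, the space of nondegenerate maps has one whenever $n\ge g$.

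Here is the construction. Let $E$ be a second free abelian group of rank $n+1$. A \emph{complete map} is a pair $(f,A)$, taken up to $\PGL(E)$, where $f:C\to\PP(E)$ is a stable map and $A$ is a complete collineation from $E$ to $V$. When $A$ is an isomorphism, this is the same as the stable map $A\circ f$.

We give the components of $C$ nonnegative weights, of total $g$, such that the weight of each connected subcurve is at least its arithmetic genus. For a subspace $U\subset E$, let $w_f(U)$ be the total weight of the components that map into $\PP(U)$. Next choose general rational numbers
\[
\theta_0>\theta_1>\dots>\theta_n,\qquad \theta_0+\dots+\theta_n=g.
\]
The position of $U$ with respect to the successive kernels of $A$ selects $\dim U$ of these numbers, whose sum we call $\theta_A(U)$. We say that $(f,A)$ is \emph{$\theta$-stable} if
\[
w_f(U)<\theta_A(U)\quad\text{for all } 0\ne U\subsetneq E,
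\]
and we let $M^\theta$ be the stack of $\theta$-stable complete maps. Our main theorem is the following.

\begin{theo}\label{main}
Let $g\le r\le n$ and $d\ge g+r$. For suitable $\theta$, the following hold.
\begin{enumerate}
\item $M^\theta$ is a normal crossings compactification of $\Mo^r$ over $\ZZ$. The action of $\PGL(V)$ and the morphism to $\Mbar_g$ extend to it.
\item $M^\theta$ has finite diagonal and a projective coarse space, and it is Deligne--Mumford in characteristic zero. Its geometric fibers are irreducible of dimension $(n+1)d+(n-3)(1-g)$.
\item For every $k\ge1$, the direct image on $\Mo^r$ of $f^*\cO(k)$ extends canonically to a vector bundle on $M^\theta$, together with the sections defined by forms of degree $k$.
\end{enumerate}
For other values of $\theta$, the stack $M^\theta$ is $\cK(V)$. The coarse spaces of all the $M^\theta$ are GIT quotients of one projective scheme.
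\end{theo}

The bound on $d$ only says that $\Mo^r$ is nonempty. The reason behind the theorem is short. If $H^1(C,f^*\cO(1))\ne0$, then some subspace has $w_f(U)\ge\dim U$, and stability forbids this as soon as $\theta_0<1$. When a family tends to such a map, we change coordinates on the target until the offending subcurve spreads out. The complete collineation records the degenerate change of coordinates.

For a fixed general curve, no relation between $g$ and $n$ is needed.

\begin{theo}\label{fixed}
Let $C_0$ be a smooth curve of genus $g$ over an algebraically closed field, all of whose Petri maps are injective. For all $n$ and $d$ and suitable $\theta$, the fiber of $M^\theta\to\Mbar_g$ over $C_0$ is a normal crossings compactification of the space of nondegenerate maps $C_0\to\PP^n$ of degree $d$. Its coarse space is projective.
\end{theo}

Our compactification is not a blowup of the main component of $\cK(V)$. Over $\ZZ$ this cannot be avoided.

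\begin{theo}\label{nogo}
For every prime $p$ there is a genus $g$ with the following property, for all large $n$, all $d$ large compared with $n$, and all $r$. Let $R$ be a complete discrete valuation ring of characteristic zero with residue field $\overline\FF_p$. Then the inclusion $\Mo^r_R\subset\cK(V)_R$ does not extend to a morphism from any normal crossings compactification of $\Mo^r_R$ over $R$.
\end{theo}

Earlier work proceeds by blowing up $\cK(V)$. Genus one is due to Vakil and Zinger \cite{VZ2}, with later treatments by Hu and Li \cite{HL} and by Ranganathan, Santos-Parker and Wise \cite{RSW}. Genus two is due to Hu, Li and Niu \cite{HLN} and to Battistella and Carocci \cite{BC}. In all genera, Cobos Rabano, Mann, Manolache and Picciotto \cite{CMMP} make the direct image sheaves locally free, without making the space smooth. The results in genus one and two allow every $n$ and include degenerate maps, so Theorem~\ref{main} does not contain them. As far as we know, no modular normal crossings compactification of a space $\Mo^r$ was available for $g\ge3$. Over $\ZZ$ or in positive characteristic, even the existence of a normal crossings compactification does not follow from known resolution theorems.

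Several ideas are borrowed. Dividing a space of curves in $\PP^n$ by the projective group, and deducing nonspeciality from stability, go back to Gieseker and Caporaso \cite{Ca1,Ca2}. Their quotients concern complete linear series. Giansiracusa, Jensen and Moon \cite{GJM} use GIT quotients of spaces of stable maps in genus zero. Our weights form a universal polarization of the kind studied by Kass and Pagani \cite{KP}, and the inequality they satisfy is the one characterizing break divisors \cite{ABKS}. Complete collineations \cite{Vai} enter the study of maps from a fixed curve in \cite{HLS} and \cite{CL}. Variation of GIT is due to Dolgachev and Hu \cite{DH} and to Thaddeus \cite{Th}.

We do not treat moving curves with $r<g$. Our construction fails there (Proposition~\ref{sharp}), and for $2\le n\le g-3$ the space $\Mo^n$ can itself have excess dimension. The cases $r=g-1$ and $r=g-2$ remain to be studied, as does the behavior of virtual classes when $\theta$ crosses a wall.

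We work over $\ZZ$. A point means a geometric point, and in statements about a point we extend scalars to its field $\kk$ without changing notation.

\section{Conventions and Known Results}

\begin{say}
A curve is connected, projective and nodal. A subcurve is a union of irreducible components. We write $c:C\to\overline C$ for the stabilization of a curve of genus $g$. The stack $\fM_g$ of all curves of genus $g$ is smooth, and the singular curves form a relative normal crossings divisor in it. The space $\PP(E)$ parameterizes lines in $E$. We put $G=\PGL(E)$.
\end{say}

\begin{say}\label{kont}
Write $\cK=\cK(E)$. The morphism $\cK\to\fM_g$ is smooth at every $f$ with $H^1(C,f^*T_{\PP(E)})=0$.

By \cite[Theorem 2.8]{AO}, $\cK$ is a proper Artin stack with finite diagonal, and its coarse space $\bK$ is projective. The proof uses Koll\'ar's criterion \cite{Ko}, and the ample class it produces is the determinant of the direct image of a power of $\omega\otimes f^*\cO(3)$. We call this class $\cA$. By its definition it is $\SL(E)$-linearized.

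A power of any line bundle on $\cK$ descends to $\bK$, by taking norms along local finite flat presentations. Since the formation of $\bK$ commutes with flat base change, the action of $G$ and linearizations descend as well. We therefore use the same additive notation for linearized $\QQ$-line bundles on $\cK$ and on $\bK$.
\end{say}

\begin{say}\label{cc}
The space $S$ of complete collineations from $E$ to $V$ is the closure of the set $\mathring S$ of isomorphisms modulo scalars in
\[
\prod_{k=1}^n\PP\bigl(\Hom(\textstyle\bigwedge^kE,\bigwedge^kV)\bigr).
\]
We write $A=(A_1,\dots,A_n)$ for a point and $\cO_k(1)$ for the hyperplane bundle of the $k$th factor. We use two facts \cite{Vai,TK,La}.

First, $S$ is smooth and projective over $\ZZ$, and $S\setminus\mathring S$ is a relative simple normal crossings divisor.

Second, in suitable bases $e_i$ of $E$ and $v_i$ of $V$, every point $A$ is the limit as $t\to0$ of $\operatorname{diag}(t^{\nu_0},\dots,t^{\nu_n})$, with $\nu_0\le\dots\le\nu_n$. Let $0=k_0<k_1<\dots<k_s=n+1$, where $k_1,\dots,k_{s-1}$ are the indices at which $\nu_i$ jumps. The subspaces $E_a=\langle e_i: i\ge k_a\rangle$ form the intrinsic \emph{kernel flag}
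\[
E=E_0\supsetneq E_1\supsetneq\dots\supsetneq E_s=0 .
\]
For $k_{a-1}<k\le k_a$ we have $A_k=\sum e_I^\vee\otimes v_I$, summed over the $k$-element sets $I$ with $[0,k_{a-1})\subset I\subset[0,k_a)$. Hence the image of the transpose of $A_k$ is spanned by the lines $\bigwedge^kF$, where $F\subset E^\vee$ satisfies
\begin{equation}\label{Fcond}
E_{a-1}^\perp\subset F\subset E_a^\perp,\qquad \dim F=k.
\end{equation}

The group $G$ acts on $\cK\times S$ by $\gamma(f,A)=(\gamma f,A\gamma^{-1})$.
\end{say}

\begin{say}\label{gitfacts}
Let $\cL$ be a linearized line bundle on a projective scheme $X$, let $x$ be a point, and let $\lambda$ be a one-parameter subgroup of $\SL(E)$. The orbit map $t\mapsto\lambda(t)x$ extends over $t=0$. For $0\ne v\in\cL_x$, the vectors $\lambda(t)v$ form a rational section of the pullback of $\cL$. Its order of vanishing at $t=0$ is the Hilbert--Mumford weight $\mu^\cL(x,\lambda)$. It is additive in $\cL$. For $\cO(1)$ on the projective space of a representation, it is minus the least weight occurring in $x$.

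Suppose that $\cL$ is ample. Then $x$ is semistable if and only if $\mu^\cL(x,\lambda)\ge0$ for all $\lambda$, and stable, with finite stabilizer, if and only if $\mu^\cL(x,\lambda)>0$ for all nontrivial $\lambda$ \cite[Theorem 2.1]{MFK}. Over $\ZZ$, the semistable points form an open subscheme $X^{ss}$, with a projective quotient $X\git G$ \cite{Se}. If all semistable points are stable, then $[X^{ss}/G]$ is proper over $\ZZ$, with finite diagonal and coarse space $X\git G$ \cite[Theorems 8.3.2 and 9.1.4]{Al}.
\end{say}

\section{Weights of Subcurves}

\subsection{A polarization of degree $g$}

\begin{say}
The universal stable curve $\Mbar_{g,1}$ is smooth over $\ZZ$. For $1\le h<g/2$, let $D_h$ be the divisor of points that lie on the genus $h$ side of a node separating the curve into pieces of genera $h$ and $g-h$. Define the $\QQ$-line bundle
\[
\varphi=\frac1{2g-2}\Bigl(g\,\omega-\sum_{1\le h<g/2}(g-2h)D_h\Bigr).
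\]
The \emph{weight} of a subcurve $Y$ of a curve $C$ of genus $g$ is
\[
w(Y)=\deg\bigl(c^*\varphi|_Y\bigr)\in\tfrac1{2g-2}\ZZ .
\]
It is additive over irreducible components.
\end{say}

\begin{prop}\label{weight}
We have $w(C)=g$, and $w(Y)\ge p_a(Y)$ for every connected subcurve $Y$. In particular, every component has nonnegative weight.
\end{prop}

\begin{proof}
Suppose first that $C$ is stable. On a one-parameter smoothing with regular total space, $D_h$ restricts to the sum of the genus $h$ sides of the nodes of type $(h,g-h)$. Each such node therefore contributes degree $-1$ to its component on the genus $h$ side, degree $+1$ to its other component, and nothing elsewhere.

Put $p=p_a(Y)$, and consider the nodes joining $Y$ to the rest of $C$. Suppose that $m$ of them separate $C$, with far sides of genera $h_1,\dots,h_m$, and that $m'$ do not. The $i$th separating node contributes $2h_i-g$ to the degree of $-\sum(g-2h)D_h$ on $Y$, whether $h_i$ is less than, equal to or greater than $g/2$. Thus
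\[
(2g-2)\,w(Y)=g(2p-2+m+m')+\sum_i(2h_i-g)=g(2p-2+m')+2\sum_ih_i .
\]
If $m'=0$, then $\sum h_i=g-p$, and the right side equals $(2g-2)p$. This includes the case $Y=C$. If $m'>0$, then $m'\ge2$, because a nonseparating node lies on a cycle of the dual graph, and a cycle that leaves $Y$ must return to it. The right side is then at least $2gp$.

Now let $C$ be arbitrary. If $c(Y)$ is a point, then $Y$ is a tree of rational curves and $w(Y)=p_a(Y)=0$. Otherwise $Y'=c(Y)$ is a connected subcurve of $\overline C$ with $w(Y')=w(Y)$, and it suffices to show that $p_a(Y')\ge p_a(Y)$. The sheaf $R^1c_*\cO_Y$ is a quotient of $R^1c_*\cO_C=0$. The cokernel of $\cO_{Y'}\to c_*\cO_Y$ has finite length. So $H^1(\cO_{Y'})$ surjects onto $H^1(c_*\cO_Y)=H^1(\cO_Y)$.
\end{proof}

\subsection{Special maps and heavy subspaces}

\begin{say}
For a stable map $f:C\to\PP(E)$ and a subspace $U\subset E$, set
\[
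w_f(U)=\sum_{f(Z)\subset\PP(U)}w(Z),
\]
where $Z$ runs over the irreducible components of $C$. Then $0\le w_f(U)\le g$.
\end{say}

\begin{prop}\label{special}
If $H^1(C,f^*\cO(1))\ne0$, then there is a subspace $U\subset E$ with
\[
1\le\dim U\le g\qquad\text{and}\qquad w_f(U)\ge\dim U .
\]
\end{prop}

\begin{proof}
By Serre duality there is a nonzero section $\eta$ of $\omega_C\otimes f^*\cO(-1)$. Take the union of the components on which $\eta$ is not identically zero, and let $Y$ be a connected component of this union. The section $\eta$ vanishes at the nodes joining $Y$ to the rest of $C$. Hence
\[
\eta|_Y\in H^0\bigl(Y,\omega_Y\otimes f^*\cO(-1)\bigr)\subset E\otimes H^0(Y,\omega_Y).
\]
Let $U$ be the image of the corresponding linear map $H^0(Y,\omega_Y)^\vee\to E$. Then $1\le\dim U\le p_a(Y)\le g$. At a general point $y$ of any component of $Y$, the value $\eta(y)$ spans the line $f(y)$ and lies in $U$. So $f(Y)\subset\PP(U)$. By Proposition~\ref{weight},
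\[
w_f(U)\ge w(Y)\ge p_a(Y)\ge\dim U .\qedhere
\]
\end{proof}

\section{Stable Complete Maps}

\subsection{The stability condition}

\begin{say}\label{param}
A \emph{stability parameter} is a sequence of rational numbers $\theta_0>\dots>\theta_n$ with sum $g$ such that
\begin{equation}\label{generic}
\sum_{i\in I}\theta_i\notin\tfrac1{2g-2}\ZZ\quad\text{for all }\ \emptyset\ne I\subsetneq\{0,\dots,n\}.
\end{equation}
Put $\Theta(j)=\theta_0+\dots+\theta_{j-1}$. This function is strictly concave, with $\Theta(0)=0$ and $\Theta(n+1)=g$. It is therefore positive for $j\ge1$, and there is a unique integer $r(\theta)\in[0,n]$ such that
\[
\Theta(j)<g\ \text{ for } j\le r(\theta),\qquad \Theta(j)>g\ \text{ for } r(\theta)<j\le n.
\]
Since $g\le\Theta(r(\theta)+1)\le(r(\theta)+1)\theta_0$, the condition $\theta_0<1$ implies $r(\theta)\ge g$.
\end{say}

\begin{lemm}\label{exist}
For each $0\le r\le n$ there is a stability parameter with $r(\theta)=r$. If $r\ge g$, it can be chosen with $\theta_0<1$.
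\end{lemm}

\begin{proof}
If $r=n$, start with all $\theta_i$ equal to $g/(n+1)$. If $r<n$, choose $\sigma$ with $r\sigma<g<(r+1)\sigma$, and start with
\[
\theta_0=\dots=\theta_r=\sigma,\qquad \theta_{r+1}=\dots=\theta_n=\frac{g-(r+1)\sigma}{n-r}<0.
\]
In both cases the required strict inequalities for $\Theta$ hold, and $\theta_0<1$ if $r\ge g$. A small perturbation with sum $g$ makes the sequence rational and strictly decreasing, and achieves \eqref{generic}.
\end{proof}

\begin{say}\label{thetaA}
Let $A\in S$ have kernel flag $E_\bullet$, and let $U\subset E$. Put
\[
u_a=\dim(U\cap E_{a-1})-\dim(U\cap E_a)\le k_a-k_{a-1},
\]
and define
\[
I_A(U)=\bigcup_{a=1}^s\{k_{a-1},\dots,k_{a-1}+u_a-1\},\qquad \theta_A(U)=\sum_{i\in I_A(U)}\theta_i .
\]
The set $I_A(U)$ has $\dim U$ elements. So
\begin{equation}\label{upper}
\theta_A(U)\le\Theta(\dim U)\le\theta_0\dim U,
\end{equation}
and the first inequality is an equality when $A$ is an isomorphism.

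Let $\rho_k(U)$ be the rank of the restriction $F\to U^\vee$ for a general $F$ as in \eqref{Fcond}, and put $\rho_0(U)=0$. For $k_{a-1}<k\le k_a$ we have $\rho_k(U)=\rho_{k_{a-1}}(U)+\min(k-k_{a-1},u_a)$. Thus $\rho_{i+1}(U)-\rho_i(U)$ is $1$ for $i\in I_A(U)$ and $0$ otherwise.
\end{say}

\begin{defi}
A point $(f,A)$ of $\cK\times S$ is \emph{$\theta$-stable} if $w_f(U)<\theta_A(U)$ for every subspace $0\ne U\subsetneq E$.
\end{defi}

By \eqref{generic} there is a number $\delta>0$, depending only on $\theta$, such that
\begin{equation}\label{gap}
|\theta_A(U)-w_f(U)|\ge\delta
\end{equation}
for all $f$, all $A$ and all $0\ne U\subsetneq E$.

\subsection{Hilbert--Mumford weights}

\begin{say}\label{onePS}
Let $\lambda$ be a one-parameter subgroup of $\SL(E)$, with eigenbasis $\varepsilon_0,\dots,\varepsilon_n$ and weights $a_0\ge\dots\ge a_n$. For $1\le j\le n$, put
\[
U_j=\langle\varepsilon_0,\dots,\varepsilon_{j-1}\rangle,\qquad b_j=a_{j-1}-a_j\ge0 .
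\]
Then
\begin{equation}\label{ai}
a_i=a_n+\sum_{j>i}b_j,\qquad a_n=-\sum_j\frac{j\,b_j}{n+1}.
\end{equation}
For $x\in\PP(E)$, let $[x\in U_j]$ be $1$ if $x$ lies in $\PP(U_j)$ and $0$ otherwise. By \eqref{ai},
\begin{equation}\label{point}
\mu^{\cO(1)}(x,\lambda)=\sum_jb_j\Bigl(\frac j{n+1}-[x\in U_j]\Bigr).
\end{equation}
\end{say}

\begin{say}
We need two linearized $\QQ$-line bundles, on $\cK$ and on $S$ respectively:
\[
\cH=\langle f^*\cO(1),\,c^*\varphi\rangle,\qquad \cN=\sum_{k=1}^n(\theta_{k-1}-\theta_k)\,\cO_k(1).
\]
The bundle $\cN$ is ample. The brackets denote the Deligne pairing on the universal curve \cite{De}. This pairing is bilinear and commutes with base change. Over a complete curve its degree is the intersection number. For a section $D$ in the smooth locus, $\langle L,\cO(D)\rangle=L|_D$ functorially in $L$.
\end{say}

\begin{prop}\label{mu}
With the notation of \ref{onePS},
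\begin{enumerate}
\item $\displaystyle\mu^{\cH}(f,\lambda)=\sum_jb_j\Bigl(\frac{gj}{n+1}-w_f(U_j)\Bigr)$;
\item $\displaystyle\mu^{\cN}(A,\lambda)=\sum_jb_j\Bigl(\theta_A(U_j)-\frac{gj}{n+1}\Bigr)$.
\end{enumerate}
\end{prop}

\begin{proof}
(1). The family $\lambda(t)\circ f$ extends to a stable map $f_R:\cC\to\PP(E)$ over a discrete valuation ring $R$ finite over $\kk[[t]]$. We normalize orders of vanishing so that $t$ has order one. The stabilization of $\cC$ is generically constant, hence equals $\overline C\times\Spec R$. There is a finite set $\Sigma\subset\overline C(\kk)$ such that $\cC\to\overline C\times\Spec R$ is an isomorphism away from $\Sigma\times\Spec R$.

Enlarge $\Sigma$ to contain the nodes. Enlarge it further so that, for $x\notin\Sigma$, the point $f(x)$ lies in $\PP(U_j)$ only if the whole component through $x$ maps into $\PP(U_j)$. Write
\[
(2g-2)\,\varphi|_{\overline C}\cong\cO\Bigl(\sum m_ix_i\Bigr),\qquad x_i\notin\Sigma .
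\]
The $x_i$ define sections of $\cC$. Over $R$, the bundle $(2g-2)\cH$ is the tensor product of the $m_i$th powers of the restrictions of $f_R^*\cO(1)$ to these sections. The linearization acts only on the first entry of the pairing, so this identification respects the trivializations given by $\lambda$ on the generic fiber. Therefore
\[
(2g-2)\,\mu^\cH(f,\lambda)=\sum_im_i\,\mu^{\cO(1)}(f(x_i),\lambda).
\]
The $m_i$ on a component $Z$ add up to $(2g-2)w(Z)$, and the components contracted by $c$ have weight zero. Now (1) follows from \eqref{point} and $w(C)=g$.

(2). For a $k$-element set $I$, put $a_I=\sum_{i\in I}a_i$. The component $A_k(\varepsilon_I)$ of $A_k$ has weight $-a_I$. So $\mu^{\cO_k(1)}(A,\lambda)$ is the largest $a_I$ with $A_k(\varepsilon_I)\ne0$. By \ref{cc}, this nonvanishing means that some $F$ as in \eqref{Fcond} has nonzero $I$th Pl\"ucker coordinate. By \eqref{ai},
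\[
a_I=ka_n+\sum_jb_j\,\#\bigl(I\cap[0,j)\bigr).
\]
For such $F$ and $I$, the number $\#(I\cap[0,j))$ is at most the rank of $F\to U_j^\vee$. The pivot set of $F$ attains these ranks for all $j$ at once, and a general $F$ maximizes all of them. Hence
\[
\mu^{\cO_k(1)}(A,\lambda)=\sum_jb_j\Bigl(\rho_k(U_j)-\frac{kj}{n+1}\Bigr).
\]
Summation by parts, using \ref{thetaA} and $\rho_{n+1}(U_j)=j$, gives
\[
\sum_{k=1}^n(\theta_{k-1}-\theta_k)\rho_k(U_j)=\theta_A(U_j)-j\theta_n,\qquad
\sum_{k=1}^n(\theta_{k-1}-\theta_k)k=g-(n+1)\theta_n .
\]
Combining the last three equations proves (2).
\end{proof}

\subsection{Comparison with GIT stability}

\begin{lemm}\label{ample}
Let $\cB$ be the pullback to $\bK$ of an ample class on the coarse space of $\Mbar_g$. For every rational $\epsilon>0$, the class $\cH+\epsilon\cA+N\cB$ is ample when $N$ is large.
\end{lemm}

\begin{proof}
We claim that $\cH$ is nef on the geometric fibers over the coarse space of $\Mbar_g$. A curve in such a fiber is dominated by a smooth projective curve $B$ carrying a family of stable maps $\cC\to B$. After a finite cover of $B$, we may assume that its stabilization is $\overline C\times B$. By Proposition~\ref{weight}, $\varphi$ is nef on $\overline C$. So $c^*\varphi$ and $f^*\cO(1)$ are both nef on the projective surface $\cC$, and their intersection number $\deg_B\cH$ is nonnegative.

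It follows that $\cH+\epsilon\cA$ is ample on every fiber, hence relatively ample. The lemma follows.
\end{proof}

\begin{prop}\label{git}
There is an ample linearized class $\cL$ on $X=\bK\times S$ for which the semistable, the stable and the $\theta$-stable points all coincide.
\end{prop}

\begin{proof}
A multiple of $\cA$ embeds $\bK$ equivariantly by a finitely generated representation of $\SL(E)$, which has finitely many weights. So there is a constant $\kappa$ with $|\mu^\cA(f,\lambda)|\le\kappa\sum b_j$ for all $f$ and $\lambda$, in all characteristics. Choose a rational $\epsilon>0$ with $\epsilon\kappa<\delta$, and put
\[
\cL=\cH+\epsilon\cA+N\cB+\cN,\qquad N\gg0 .
\]
This is ample by Lemma~\ref{ample}, and a multiple of it is $G$-linearized. The class $\cB$ comes from a space with trivial action, so it has weight zero. By Proposition~\ref{mu},
\[
\mu^\cL\bigl((f,A),\lambda\bigr)=\sum_jb_j\bigl(\theta_A(U_j)-w_f(U_j)\bigr)+\epsilon\,\mu^\cA(f,\lambda).
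\]
If $(f,A)$ is $\theta$-stable, then \eqref{gap} shows that this is positive for every nontrivial $\lambda$. If it is not, then some $U$ has $\theta_A(U)-w_f(U)\le-\delta$. Take $\lambda$ with $U_{\dim U}=U$ and with $b_{\dim U}$ the only nonzero $b_j$. The weight is then negative.
\end{proof}

\begin{defi}
By Proposition~\ref{git}, the $\theta$-stable points form an open substack $(\cK\times S)^\theta$. We set
\[
M^\theta=\bigl[(\cK\times S)^\theta/G\bigr].
\]
\end{defi}

An object of $M^\theta$ over a scheme thus consists of a $\PP^n$-bundle $P$, locally trivial in the \'etale topology, a family of stable maps to $P$, and a complete collineation from $P$ to $\PP(V)$, such that each geometric fiber is $\theta$-stable. The group $\PGL(V)$ acts on $M^\theta$ through $S$, and stabilization of the source defines a morphism $M^\theta\to\Mbar_g$.

\section{The Main Theorems and Their Proofs}

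\subsection{Properness and the interior}

\begin{theo}\label{proper}
Let $\theta$ be any stability parameter.
\begin{enumerate}
\item $M^\theta$ is proper over $\ZZ$ and has finite diagonal. Its coarse space is the projective scheme $X\git G$ defined by the class $\cL$ of Proposition~\ref{git}.
\item The open substack on which $C$ is smooth and $A$ is an isomorphism is $\Mo^{r(\theta)}$.
\item If $r(\theta)=0$, then $M^\theta=\cK(V)$.
\end{enumerate}
\end{theo}

\begin{proof}
(1). By Proposition~\ref{git} and \ref{gitfacts}, the stack $[X^{ss}/G]$ has all these properties. Pull the morphism $M^\theta\to[X^{ss}/G]$ back along the smooth cover $X^{ss}\to[X^{ss}/G]$. The result is the coarse moduli morphism $(\cK\times S)^\theta\to X^{ss}$, which is proper with finite diagonal. So $M^\theta$ is proper with finite diagonal, and it has the same coarse space as $[X^{ss}/G]$.

(2). Since $\mathring S$ is a $G$-torsor, $(f,A)\mapsto A\circ f$ identifies $[(\cK\times\mathring S)/G]$ with $\cK(V)$. On this locus, stability reads $w_f(U)<\Theta(\dim U)$. Let $C$ be smooth, and let $\PP(W)$ be the span of $f(C)$. Then $w_f(U)$ is $g$ if $U\supset W$, and is $0$ otherwise. So $f$ is stable if and only if $\Theta(j)>g$ for $\dim W\le j\le n$. By \ref{param}, this means that $\dim\PP(W)\ge r(\theta)$.

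(3). Here $\Theta(j)>g$ for $1\le j\le n$, so every pair with $A\in\mathring S$ is stable. If $A\notin\mathring S$, take $U=E_1$. Then $\theta_A(U)=g-\Theta(k_1)<0\le w_f(U)$, so the pair is unstable.
\end{proof}

\subsection{Smoothness and the boundary}

\begin{theo}\label{smooth}
Suppose that $\theta_0<1$, and put $r=r(\theta)$.
\begin{enumerate}
\item Every $\theta$-stable $(f,A)$ has $H^1(C,f^*\cO(k))=0$ for all $k\ge1$.
\item $M^\theta$ is smooth over $\ZZ$, and $M^\theta\setminus\Mo^r$ is a relative normal crossings divisor.
\item $M^\theta$ is nonempty if and only if $d\ge g+r$. Its geometric fibers are then irreducible of dimension $(n+1)d+(n-3)(1-g)$.
\end{enumerate}
\end{theo}

\begin{proof}
(1). Suppose that $H^1(C,f^*\cO(1))\ne0$, and take $U$ as in Proposition~\ref{special}. Since $n\ge r\ge g$ by \ref{param}, $U$ is a proper subspace. Stability and \eqref{upper} give
\[
\dim U\le w_f(U)<\theta_A(U)\le\theta_0\dim U<\dim U,
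\]
which is absurd. This settles $k=1$. For larger $k$, the sheaf $f^*\cO(k)$ is a quotient of a sum of copies of $f^*\cO(1)$.

(2). By the Euler sequence, $f^*T_{\PP(E)}$ is also such a quotient, so its $H^1$ vanishes. By \ref{kont}, the morphism
\[
(\cK\times S)^\theta\longrightarrow\fM_g\times S
\]
is smooth. The target is smooth over $\ZZ$. In it, the locus where $C$ is singular or $A\notin\mathring S$ is a relative normal crossings divisor. Both properties pass to $(\cK\times S)^\theta$, and then descend along the $G$-torsor $(\cK\times S)^\theta\to M^\theta$. The complement of the divisor is $\Mo^r$, by Theorem~\ref{proper}(2).

(3). By (2), $\Mo^r$ is dense in every fiber. For a map in $\Mo^r$, the bundle $L=f^*\cO(1)$ is nonspecial by (1). Hence $d+1-g=h^0(L)\ge r+1$. Conversely, if $d\ge g+r$, then a general $L$ of degree $d$ on a smooth curve is nonspecial and globally generated. A general $(n+1)$-tuple of its sections defines a point of $\Mo^r$.

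Thus $\Mo^r$ is open in the space of pairs $(C,L)$, with $L$ nonspecial, together with a point of $\PP(V\otimes H^0(L))$. This space is geometrically irreducible of dimension
\[
(4g-3)+(n+1)(d+1-g)-1=(n+1)d+(n-3)(1-g).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By Lemma~\ref{exist}, choose $\theta$ with $r(\theta)=r$ and $\theta_0<1$. Parts (1) and (2) follow from Theorems~\ref{proper} and \ref{smooth}, since finite group schemes are reduced in characteristic zero.

For (3), the scalars of $\operatorname{GL}(E)$ act with opposite weights on $f^*\cO(1)$ and on $\cO_1(1)$. So $L=f^*\cO(1)\otimes\cO_1(1)$ descends to the universal curve $\pi:\cC\to M^\theta$. The universal map $A_1:E\to V\otimes\cO_1(1)$ gives a homomorphism $V^\vee\to H^0(\cC,L)$. Over $\Mo^r$ these data are the pullback of $\cO_{\PP(V)}(1)$ and of its sections. By Theorem~\ref{smooth}(1), $\pi_*L^k$ is locally free of rank $kd+1-g$ and commutes with base change. Each element of $\Sym^kV^\vee$ defines a section of it.

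The last two assertions of the theorem are Theorem~\ref{proper}(3) and (1), with a parameter satisfying $r(\theta)=0$ supplied by Lemma~\ref{exist}.
\end{proof}

The hypothesis $\theta_0<1$ is exactly what the construction needs.

\begin{prop}\label{sharp}
Let $d\ge g+n$. If $\theta_0>1$, as is the case whenever $r(\theta)<g$, then every geometric fiber of $M^\theta$ is reducible.
\end{prop}

\begin{proof}
The nondegenerate nonspecial maps from smooth curves form a nonempty open substack of $M^\theta$, of dimension $e=(n+1)d+(n-3)(1-g)$. Now take a nondegenerate nonspecial map of degree $d$ from a smooth curve of genus $g-1$, attach a contracted elliptic tail, and let $A$ be an isomorphism. The tail has weight $1$, so $w_f(U)\le1$ for all proper $U$. By concavity, $\Theta(j)>1$ for $j\ge1$. So these pairs are stable. They form a family of dimension $e+(n-3)+2\ge e$, disjoint from the open substack above.
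\end{proof}

\begin{say}
For $2\le n\le g-3$ there is a difficulty in the interior as well. Take $d=2n$, and compose the double cover of a hyperelliptic curve with a rational normal curve. These maps form a family in $\Mo^n$ of dimension $2g-2+(n+1)^2$. This exceeds the expected dimension by $(n-1)(g-n-2)>0$.
\end{say}

\subsection{Maps from a fixed curve}

\begin{say}
The Petri maps of a smooth curve $C_0$ are the multiplication maps
\[
H^0(L)\otimes H^0(\omega\otimes L^{-1})\longrightarrow H^0(\omega),
\]
for line bundles $L$ on $C_0$. On a general curve they are all injective \cite{Gi}.
\end{say}

\begin{proof}[Proof of Theorem~\ref{fixed}]
Choose $\theta$ with $r(\theta)=n$. By Theorem~\ref{proper}, the fiber over $C_0$ is proper, and its interior is the space of nondegenerate maps from $C_0$. It is finite over $M^\theta_\kk$, so its coarse space is projective.

Let $(f,A)$ be a point of the fiber. Then $C$ is $C_0$ with rational trees attached, and $w(C_0)=g$. If $f(C_0)$ lay in $\PP(U)$ for a proper subspace $U$, we would have
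\[
g=w_f(U)<\theta_A(U)\le\Theta(\dim U)<g .
\]
So $f|_{C_0}$ is nondegenerate. The bundle $f^*T_{\PP(E)}$ is globally generated, so the rational trees do not affect its $H^1$. By the Euler sequence, with $L=f^*\cO(1)|_{C_0}$, this $H^1$ is dual to the kernel of
\[
E^\vee\otimes H^0(C_0,\omega\otimes L^{-1})\longrightarrow H^0(C_0,\omega).
\]
The kernel is zero, because $E^\vee$ injects into $H^0(C_0,L)$ and the Petri map is injective. Thus $\cK\to\fM_g$ is smooth at $f$.

Finally, $\fM_g\to\Mbar_g$ is smooth at $C$, and the singular curves form a relative normal crossings divisor there. Indeed, the parameters smoothing the nodes are independent of the deformations of $C_0$. We conclude as in the proof of Theorem~\ref{smooth}(2).
\end{proof}

\subsection{Compactifications that map to Kontsevich's space}

\begin{proof}[Proof of Theorem~\ref{nogo}]
Put $\kk=\overline\FF_p$. By \cite[Theorem 1.1, M1b]{Va}, every singularity of finite type over $\ZZ$ occurs, up to smooth parameters, on a space of maps from smooth curves to projective space. Apply this to $\Spec\FF_p$. We obtain a smooth curve $C_0$ over $\kk$ and a map $h:C_0\to\PP^m$, of some degree $e$, such that the pair has no lifting to any $R$ as in the theorem. The genus $g$ of $C_0$ is at least $2$, since the spaces of maps from smooth curves of lower genus are smooth over $\ZZ$. Let
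\[
n\ge\max(m,g),\qquad d\ge\max(e,\,g+n),
\]
and regard $\PP^m$ as a coordinate subspace of $\PP^n$. Suppose that $\cX$ is a normal crossings compactification of $\Mo^r_R$ with a morphism to $\cK(V)_R$ extending the inclusion.

Choose an effective divisor $D$ of degree $d-e$ on $C_0$, and put $L=h^*\cO(1)(D)$. The coordinates of $h$ give an element $\sigma\in V\otimes H^0(L)$. Since $d\ge2g$ and $d+1-g\ge n+1$, some $\tau\in V\otimes H^0(L)$ defines a nondegenerate morphism. Then $\sigma+t\tau$ is a point of $\Mo^r$ over $\kk((t))$. As $\cX$ is proper, this point has a limit $x\in\cX(\kk)$ after a finite extension. The image of $x$ in $\cK(V)$ is the stable limit $f:C\to\PP^n$. It consists of $C_0$, mapping by $h$, with rational trees attached.

Take a smooth chart of $\cX$ at $x$, with complete local ring $R[[x_1,\dots,x_N]]$, in which the boundary is $x_1\cdots x_l=0$. Near a node $\nu$ of $C$, the family of curves over this ring has an equation $uv=t_\nu$. The element $t_\nu$ is not a unit, and it is invertible away from the boundary. By unique factorization, it is a unit times a nontrivial monomial in $x_1,\dots,x_l$. So every $t_\nu$ vanishes at the $R$-point $x_1=\dots=x_N=0$.

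Over this $R$-point all the nodes of $C$ persist. Separating them, we obtain a lifting of $C_0$ to $R$, with a map to $\PP^n_R$ that lifts $h$. Its image misses the coordinate subspace complementary to $\PP^m$, because the image of the special fiber does. Projecting to $\PP^m_R$ gives a lifting of $(C_0,h)$, a contradiction.
\end{proof}

\section{The Topology of the Space of Maps}

\begin{say}
Because $M^\theta$ is a normal crossings compactification over all of $\Spec\ZZ$, it shows that the cohomology of the open space $\Mo^r$ does not depend on the characteristic.
\end{say}

\begin{prop}\label{coh}
Let $g\le r\le n$, let $p\ne\ell$ be primes, and let $\Lambda=\ZZ/\ell^m\ZZ$. Then for all $i$,
\[
H^i\bigl(\Mo^r_{\overline\QQ},\Lambda\bigr)\cong H^i\bigl(\Mo^r_{\overline\FF_p},\Lambda\bigr),
\]
and the Galois action on the left side is unramified at $p$.
\end{prop}

\begin{proof}
Choose $\theta$ as in Theorem~\ref{smooth}, and let $j:\Mo^r\to M^\theta$ be the inclusion. The complex $Rj_*\Lambda$ is locally acyclic over $\ZZ[1/\ell]$, and its formation commutes with base change. These statements are local in the smooth topology, and they hold for the complement of a relative normal crossings divisor in a smooth scheme \cite[Th.\ finitude, Appendice]{SGA}. So $Rj_*\Lambda$ has no vanishing cycles at $p$. The proposition now follows from proper base change for Artin stacks \cite{Ol}, applied to $M^\theta\to\Spec\ZZ$.
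\end{proof}

In favorable cases the complete collineations split off, leaving a compactification of the moduli of linear series.

\begin{prop}
Suppose that $n\ge g$ and that $n+1$ is prime to $g(g-1)$. Let $\cK^{s}\subset\cK$ be the locus where
\[
w_f(U)<\frac{g\dim U}{n+1}\quad\text{for all } 0\ne U\subsetneq E .
\]
Then $\cG=[\cK^s/G]$ is a normal crossings compactification, over $\ZZ$, of the stack of base point free linear series of dimension $n$ and degree $d$ on smooth curves of genus $g$. For $\theta$ close to the constant sequence, $M^\theta$ is a fiber bundle over $\cG$ with fiber $S$.
\end{prop}

\begin{proof}
For $1\le j\le n$, the number $gj/(n+1)$ does not lie in $\frac1{2g-2}\ZZ$. So when all $\theta_i$ are close to $g/(n+1)$, we have $(\cK\times S)^\theta=\cK^s\times S$. This gives the bundle $M^\theta\to\cG$, and $\theta_0<1$. The bundle map is smooth, proper and surjective. Hence properness of $\cG$, its smoothness and the normal crossings property follow from those of $M^\theta$. The interior of $\cG$ consists of the nondegenerate maps from smooth curves modulo $G$, and these are the base point free linear series.
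\end{proof}

\begin{thebibliography}{CMMP}

\bibitem[AO]{AO} D. Abramovich and F. Oort, \emph{Stable maps and Hurwitz schemes in mixed characteristics}, Contemp. Math. 276 (2001), 89--100; arXiv:math/9808074.

\bibitem[Al]{Al} J. Alper, \emph{Adequate moduli spaces and geometrically reductive group schemes}, Algebr. Geom. 1 (2014), 489--531.

\bibitem[ABKS]{ABKS} Y. An, M. Baker, G. Kuperberg and F. Shokrieh, \emph{Canonical representatives for divisor classes on tropical curves and the matrix-tree theorem}, Forum Math. Sigma 2 (2014), e24.

\bibitem[BC]{BC} L. Battistella and F. Carocci, \emph{A smooth compactification of the space of genus two curves in projective space: via logarithmic geometry and Gorenstein curves}, Geom. Topol. 27 (2023), 1203--1272.

\bibitem[Ca1]{Ca1} L. Caporaso, \emph{A compactification of the universal Picard variety over the moduli space of stable curves}, J. Amer. Math. Soc. 7 (1994), 589--660.

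\bibitem[Ca2]{Ca2} L. Caporaso, \emph{Linear series on semistable curves}, Int. Math. Res. Not. (2011); arXiv:0812.1682.

\bibitem[CL]{CL} A. Cela and C. Lian, \emph{Complete quasimaps to $\mathrm{Bl}_{\PP^s}(\PP^r)$}, arXiv:2505.14672.

\bibitem[CMMP]{CMMP} A. Cobos Rabano, E. Mann, C. Manolache and R. Picciotto, \emph{Higher genus reduced Gromov--Witten invariants via desingularizations of sheaves}, arXiv:2310.06727.

\bibitem[De]{De} P. Deligne, \emph{Le d\'eterminant de la cohomologie}, Contemp. Math. 67 (1987), 93--177.

\bibitem[SGA]{SGA} P. Deligne et al., \emph{Cohomologie \'etale (SGA $4\frac12$)}, Lecture Notes in Math. 569, Springer, 1977.

\bibitem[DH]{DH} I. Dolgachev and Y. Hu, \emph{Variation of geometric invariant theory quotients}, Publ. Math. IH\'ES 87 (1998), 5--56.

\bibitem[GJM]{GJM} N. Giansiracusa, D. Jensen and H.-B. Moon, \emph{GIT compactifications of $M_{0,n}$ and flips}, Adv. Math. 248 (2013), 242--278.

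\bibitem[Gi]{Gi} D. Gieseker, \emph{Stable curves and special divisors: Petri's conjecture}, Invent. Math. 66 (1982), 251--275.

\bibitem[HL]{HL} Y. Hu and J. Li, \emph{Genus-one stable maps, local equations, and Vakil--Zinger's desingularization}, Math. Ann. 348 (2010), 929--963.

\bibitem[HLN]{HLN} Y. Hu, J. Li and J. Niu, \emph{Genus two stable maps, local equations and modular resolutions}, arXiv:1201.2427.

\bibitem[HLS]{HLS} Y. Hu, J. Lin and Y. Shao, \emph{A compactification of the space of algebraic maps from $\PP^1$ to $\PP^n$}, Comm. Anal. Geom. 19 (2011), 1--30.

\bibitem[KP]{KP} J. L. Kass and N. Pagani, \emph{The stability space of compactified universal Jacobians}, Trans. Amer. Math. Soc. 372 (2019), 4851--4887.

\bibitem[Ko]{Ko} J. Koll\'ar, \emph{Projectivity of complete moduli}, J. Differential Geom. 32 (1990), 235--268.

\bibitem[La]{La} L. Lafforgue, \emph{Une compactification des champs classifiant les chtoucas de Drinfeld}, J. Amer. Math. Soc. 11 (1998), 1001--1036.

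\bibitem[MFK]{MFK} D. Mumford, J. Fogarty and F. Kirwan, \emph{Geometric Invariant Theory}, third edition, Springer, 1994.

\bibitem[Ol]{Ol} M. Olsson, \emph{On proper coverings of Artin stacks}, Adv. Math. 198 (2005), 93--106.

\bibitem[RSW]{RSW} D. Ranganathan, K. Santos-Parker and J. Wise, \emph{Moduli of stable maps in genus one and logarithmic geometry, I}, Geom. Topol. 23 (2019), 3315--3366.

\bibitem[Se]{Se} C. S. Seshadri, \emph{Geometric reductivity over arbitrary base}, Adv. Math. 26 (1977), 225--274.

\bibitem[Th]{Th} M. Thaddeus, \emph{Geometric invariant theory and flips}, J. Amer. Math. Soc. 9 (1996), 691--723.

\bibitem[TK]{TK} A. Thorup and S. Kleiman, \emph{Complete bilinear forms}, in Algebraic Geometry (Sundance, 1986), Lecture Notes in Math. 1311, Springer, 1988, 253--320.

\bibitem[Vai]{Vai} I. Vainsencher, \emph{Complete collineations and blowing up determinantal ideals}, Math. Ann. 267 (1984), 417--432.

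\bibitem[Va]{Va} R. Vakil, \emph{Murphy's law in algebraic geometry: badly-behaved deformation spaces}, Invent. Math. 164 (2006), 569--590.

\bibitem[VZ1]{VZ1} R. Vakil and A. Zinger, \emph{A natural smooth compactification of the space of elliptic curves in projective space}, Electron. Res. Announc. Amer. Math. Soc. 13 (2007), 53--59.

\bibitem[VZ2]{VZ2} R. Vakil and A. Zinger, \emph{A desingularization of the main component of the moduli space of genus-one stable maps into $\PP^n$}, Geom. Topol. 12 (2008), 1--95.

\end{thebibliography}

\end{document}
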